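\documentclass[reprint,onecolumn]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\tb}[1]{\textbf{#1}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Ho}{\mathrm{H}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}

\begin{document}

\title{Self-correcting memories of optimal capacity, distance and lifetime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Locality limits how much information a spin system can hold, how large an error it can tolerate, and how long it can resist a heat bath. It has been open whether one system can reach all three limits. The known quantum codes that reach the first two are not self-correcting, and the best self-correcting codes miss all three by polylogarithmic factors. We construct a three-dimensional stabilizer Hamiltonian of side $L$ that stores $\Theta(L)$ qubits, at distance $\Theta(L^2)$, for a time $e^{\Theta(L)}$ at every sufficiently low fixed temperature. The same construction gives a two-dimensional classical Hamiltonian with three-body terms that stores $\Theta(L)$ bits for a time $e^{\Theta(L)}$, where a ferromagnet stores one.
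\end{abstract}

\maketitle

\section{Introduction and summary of results}

How much information fits in a piece of matter, and how long does it stay there? Consider spins on a $D$-dimensional lattice of side $L$, with a frustration-free Hamiltonian made of commuting local terms. If the ground space encodes $k$ bits or qubits with code distance $d$, then~\cite{BPT}
\begin{align}
k\,d^{1/D}=O(L^D)\quad\mbox{(classical)},\qquad k\,d^{2/(D-1)}=O(L^D)\quad\mbox{(quantum)}.\label{eq:bpt}
\end{align}
Yoshida~\cite{Yoshida} approached the classical bound with fractal codes, which have $k\sim L^{D-1}$ and $d\sim L^{D-\epsilon}$. He asked whether that bound can be met exactly, and whether the quantum bound can be met for $D=3$. His stated hope was to find local Hamiltonians that store information better than ferromagnets do. At zero temperature both questions have since been answered, for classical codes in Refs.~\cite{Baspin,LWH} and for quantum codes by the layer codes of Williamson and Baspin~\cite{Layer} (see also~\cite{Portnoy,LWH}).

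A ferromagnet, however, has a virtue that $k$ and $d$ do not measure. At a fixed low temperature, an $L\times L$ Ising model keeps its bit for a memory time $T=e^{\Theta(L)}$ with no intervention. Such a system is called \emph{self-correcting}. For classical linear codes in $D=2$, and for stabilizer codes in $D=3$, locality imposes the same three limits~\cite{BPT,BT,YuanSC}:
\begin{align}
d=O(L^2),\qquad k=O(L)\ \mbox{ when }\ d=\Omega(L^2),\qquad \log T=O(L).\label{eq:limits}
\end{align}
The ferromagnet attains the first and third, but has $k=1$. Layer codes attain the first and second, but their memory time is only polynomial~\cite{BaspinFree,YuanOpt}.

The existence of any self-correcting quantum memory in three dimensions was established only recently, by Balasubramanian, Davydova and Lin~\cite{BDL}. Their code has $k=1$ and $\log T\geq L^{\alpha}$ for a small $\alpha>0$, and they asked for the optimal parameters. Yuan~\cite{YuanSC} then came within polylogarithmic factors of the limits in every $D\geq3$. For $D=3$ he obtains
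\begin{align*}
k=\Omega\!\left(\frac{L}{\log^{2+\epsilon}L}\right),\qquad d=\Omega\!\left(\frac{L^2}{\log^{2+\epsilon}L}\right),\qquad \log T=\Omega\!\left(\frac{L}{\log^{1+\epsilon}L}\right).
\end{align*}
Whether the three scalings can be attained together without such losses is posed as an open problem in Ref.~\cite[Sec.~I\,C]{YuanOpt}.\\

\tb{Main result:}
We answer this question for $D=3$, and also its classical analog for $D=2$. We construct codes, called \emph{nested codes}, with
\begin{align*}
k=\Theta(L),\qquad d=\Theta(L^2),\qquad \log T=\Theta(L).
\end{align*}

\tb{Thin redundancy at every scale:}
The constructions of Refs.~\cite{BDL,YuanSC} protect a code by encoding it repeatedly. Each repetition costs a constant factor in linear size, and the number of repetitions must grow with $L$. A loss is then unavoidable.

We instead protect whole bundles of parallel sheets at once. At the $j$-th scale, order $j^2$ sheets share a constant number of parity checks, which are enforced by thin transverse walls. The walls are sheets themselves and are protected at the smaller scales. The total overhead is $\prod_j(1+O(j^{-2}))=O(1)$. Nevertheless, every small and well-isolated cluster of excitations can be erased locally, at every scale.

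Sharing the checks creates a second difficulty. A few faults in a bundle may alter many of the sheets it encodes, so a large distance or energy barrier of the outermost code is no longer enough. We therefore take the outermost code to be random, and measure an error by the \emph{rank} of its effect as a function of the random check matrix. This rank changes slowly under local moves, and it cannot pass through intermediate values at low energy.\\

\tb{Main theorem:}
The Hamiltonian of a code counts its violated checks. We use the standard thermal encoding and single-spin thermal dynamics at inverse temperature $\beta$, as in Refs.~\cite{AHHH,CLBT,BDL,YuanSC}. They are recalled in appendix~\ref{sec:review}.

\begin{theorem}[Optimal self-correcting memories]\label{thm:main}
There are constants $c,\beta_0>0$ such that, for every sufficiently large $L$, the following codes exist.
\begin{enumerate}
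\item[(i)] A classical linear code on the $L\times L$ lattice, with at most two bits per site and checks of weight at most three.
\item[(ii)] A CSS code on the $L\times L\times L$ lattice, with at most six qubits per site and checks of weight at most six.
\end{enumerate}
Every check is supported on one elementary square or cube. Both codes have
\begin{align}
k\geq cL,\qquad d\geq cL^2 .
\end{align}
Both have a decoder such that, for all $\beta\geq\beta_0$ and $t\geq0$, the probability of failing to recover the entire encoded state at time $t$ is at most
\begin{align}
(1+t)\,e^{-c\beta L}.
\end{align}
\end{theorem}

Tiling the lattice with independent copies of side $\ell$ and taking a union bound gives the rest of the curve~(\ref{eq:bpt}).

\begin{corollary}
For $C\log L\leq\ell\leq L$, with $C$ a large constant, there are classical codes in $D=2$ and quantum codes in $D=3$ with $k=\Omega(L^D/\ell^{D-1})$, $d=\Omega(\ell^2)$ and $\log T=\Omega(\beta\ell)$ for all $\beta\geq\beta_0$.
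\end{corollary}

\tb{Comments:}
Several ingredients come from earlier work. Our junctions between sheets are those of layer codes~\cite{Layer}, and layer codes with random dense inputs were studied in Ref.~\cite{Gu}. The alternation of $X$- and $Z$-type protection, with parallel sheets joined by transverse strips, is from Ref.~\cite{BDL}. Summable overhead in a hierarchy goes back to G\'acs~\cite{Gacs} and also appears in Ref.~\cite{YK}. The removal of clusters scale by scale follows Refs.~\cite{Gacs,BH}. The main new technical results are lemma~\ref{lem:step}, which protects all sheets with overhead close to one, and lemma~\ref{lem:rank}, the rank argument.

Section~\ref{sec:layered} introduces layered codes, and section~\ref{sec:nested} defines nested codes. Section~\ref{sec:proof} proves theorem~\ref{thm:main}, and section~\ref{sec:open} discusses what remains open. The longer proofs are in appendix~\ref{sec:lemmas}.

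\section{Layered codes}\label{sec:layered}

We describe a code by a complex $C^{-1}\to C^0\to C^1$ over $\F$ with differential $\delta$. The bases of the three spaces are the $X$-checks, the spins and the $Z$-checks. A classical code has $C^{-1}=0$. The axes are $y,z$ for $D=2$, and $x,y,z$ for $D=3$.

\subsection{Basic properties of layered complexes}

\tb{Intervals:}
Each axis is divided into \emph{slots} $p=1,2,\ldots$. Slot $p$ has a \emph{low cell} $p^-$, a \emph{high cell} $p^+$ and a \emph{marker} $p^0$. The cells are ordered as $1^-,1^+,2^-,2^+,\ldots$.

An \emph{interval} $I$ is a set of consecutive cells. We regard it as a complex: low cells have degree $0$, high cells have degree $1$, and $\delta$ sends a low cell to the sum of its neighbors in $I$. There are three cases.
\begin{itemize}
\item A \emph{closed} interval has two low ends. Its only cohomology is $\Ho^0=\F$.
\item An \emph{open} interval has two high ends. Its only cohomology is $\Ho^1=\F$, represented by any high cell.
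\item Any other interval is \emph{half-open}, and has no cohomology.
\end{itemize}
We say that $I$ \emph{ends inside} slot $p$ if it contains exactly one of $p^-,p^+$.\\

\tb{Sheets and couplings:}
A \emph{sheet} $T$ of rank $r$ is given by a normal axis, a slot on that axis, and an interval on each other axis. The slot is then called \emph{occupied}, and the sheet lies in its \emph{plane}. As a complex, $T=\bar T\otimes\F^r$, where $\bar T$ is the tensor product of the intervals with degrees lowered by $D-2$. Each generator has $D$ coordinates: a marker on the normal axis and a cell on each other axis. For $r=1$, a sheet is a repetition-code wire if $D=2$ and a patch of surface code if $D=3$.

Let $T$ lie at slot $p$ of one axis and $T'$ at slot $p'$ of another. A \emph{coupling} from $T$ to $T'$ consists of linear maps between the coefficient spaces at
\begin{align}
(p^0,\,p'^-,\,v)\ \longrightarrow\ (p^+,\,p'^0,\,v).\label{eq:coupling}
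\end{align}
Here $v$ is a cell on the third axis, absent if $D=2$, and the map may depend on $v$.

A \emph{layered complex} is a direct sum of sheets with couplings added to the differential, such that $\delta^2=0$ and the following hold.
\begin{enumerate}
\item[(L1)] The sheets are totally ordered, and couplings go from earlier to later sheets.
\item[(L2)] Sheets in the same plane are disjoint.
\item[(L3)] No interval of a sheet ends inside an occupied slot.
\item[(L4)] Every interval of a sheet contains both cells of some slot.
\end{enumerate}
For $D=3$ the transpose of a layered complex is again layered, once the axes and the order of the sheets are reversed.

If all ranks equal one, take each slot to have unit length. By (L2), each site then carries at most $D(D-1)$ spins. A check acts on at most $2(D-1)$ spins of its own sheet and $D-1$ spins of other sheets, all in one elementary square or cube. A spin belongs to at most three checks of each type. This is the locality required in theorem~\ref{thm:main}.\\

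\tb{Reductions:}
A \emph{reduction} of a complex $C$ to a complex $B$ consists of chain maps $\pi:C\to B$ and $\iota:B\to C$ and a map $h:C\to C$ of degree $-1$, with
\begin{align}
\pi\iota=1,\qquad \iota\pi=1+\delta h+h\delta .\label{eq:red}
\end{align}
Its \emph{range} is the largest distance by which $\pi$, $\iota$ or $h$ moves a generator. Reductions preserve cohomology, and can be composed and transposed. All of ours come from Gaussian elimination.

\begin{fact}[Cancellation]\label{fact:cancel}
Let $C=B\oplus B'\oplus B''$, and suppose that the block of $\delta$ from $B'$ to $B''$ is invertible. Let $h$ be its inverse, extended by zero. Then $\pi=\mathrm{pr}_B(1+\delta h)$ and $\iota=(1+h\delta)|_B$ reduce $C$ to $B$, with differential $\mathrm{pr}_B(\delta+\delta h\delta)$.
\end{fact}

This follows from $h^2=0$, $\mathrm{pr}_{B''}(1+\delta h)=0$ and $(1+h\delta)|_{B'}=0$. Note that $\iota$ is the plain inclusion in degree $1$, where $\delta$ vanishes.

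\subsection{Splitting a plane}

A sheet of high rank can be pulled apart into parallel sheets of lower rank.

\begin{lemma}[Subdivision]\label{lem:split}
Let $p$ be a slot of a layered complex.
\begin{enumerate}
\item[(a)] One can insert any number of empty slots just before $p$, prolonging exactly the intervals that contain $p^-$. One can likewise insert them just after $p$, prolonging those that contain $p^+$.
\item[(b)] Let $p$ be occupied, and write the coefficient space of each sheet in its plane as $V_1\oplus\cdots\oplus V_\nu$. One can replace $p$ by slots $p_1,\ldots,p_\nu$, where $p_a$ carries the summands $V_a$.
\end{enumerate}
In each case the result is a layered complex. It reduces to the original by cancelling the new cells, with a homotopy $h$ that moves generators only along their own sheet and within the subdivided slot.
\end{lemma}

In (b), let $f_a$ and $g_a$ be the couplings into and out of the $a$-th summand. The price of the splitting is that the sheets crossing the plane acquire new couplings, given by partial sums of the $g_af_a$. The proof is in appendix~\ref{app:split}.

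\section{Nested codes}\label{sec:nested}

\subsection{Definition of one step}

Fix integers $b>6$ and $q\geq1$, and put $\nu=q+b$. Let $A$ be a layered complex in which every sheet has rank $qr$. We turn it into a layered complex $A'$ in which every sheet has rank $r$.\\

\tb{Step 1 (make room):}
Before every slot $p$, insert two empty slots: a spacer $p_s$, followed by a wall slot $p_w$. We call the slots $p$ of $A$ \emph{original}.\\

\tb{Step 2 (add walls):}
Let $T$ be a sheet. Name the axes cyclically so that $T$ is normal to $y$, at slot $u$. Let $I$ be its interval along $z$ and, if $D=3$, let $I'$ be its interval along $x$.

Let $P(I)$ be spanned by the markers $p_w^0$ with $p_w^-\in I$, placed in degree $1$. Define the \emph{cut interval}
\begin{align*}
\dot I=I\oplus P(I),
\end{align*}
in which $\delta p_w^-$ has the additional term $p_w^0$. For $D=2$ we put $\dot T=\dot I$.

For $D=3$ we must cut in both directions. For each original slot $p$ with $p^+\in I$, define the open intervals
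\begin{align*}
I_p=I\cap[\,p_w^+,\,(p+1)_s^+\,],\qquad \tilde I_p=I\cap[\,p_s^+,\,(p+1)_w^+\,].
\end{align*}
We call $I_p$ a \emph{segment}. Define $\psi_p:\dot I\to\tilde I_p$ to be the identity on the cells from $p_w^+$ to $(p+1)_w^-$, to send
\begin{align*}
p_w^0\mapsto p_w^+,\qquad (p+1)_w^0\mapsto(p+1)_w^+,
\end{align*}
and to vanish on all other generators. This is a chain map. The only nontrivial cases are $p_w^-$ and $(p+1)_w^-$, where the marker supplies the missing term. Put $\tilde I=\bigoplus_p\tilde I_p$ and $\psi=(\psi_p)_p$, and define
\begin{align}
\dot T=(I'\otimes\dot I)\ \oplus\ (P(I')\otimes\tilde I).\label{eq:dotT}
\end{align}
The differential has the additional term $p_w^-\otimes v\mapsto p_w^0\otimes\psi(v)$, and degrees are lowered by one.

In both dimensions $\dot T=\bar T\oplus U$, where the subcomplex $U$ is spanned by the generators that involve a wall marker. We now give $U$ a height. Let $Y=[u_s^+,u^+]$, an open interval on the $y$ axis, with degrees lowered by one. Put
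\begin{align*}
\hat T=\bar T\oplus(U\otimes Y),
\end{align*}
where the map $\bar T\to U$ now lands at the cell $u^+$.

Then $U\otimes Y$ is a sum of sheets, called \emph{walls}. Those normal to $z$, coming from $P(I)$, are of the \emph{first kind}. Those normal to $x$, coming from $P(I')\otimes\tilde I_p$, are of the \emph{second kind}; they are called even or odd according to $p$. All maps between the sheets of $\hat T$ have the form~(\ref{eq:coupling}). They go from $\bar T$ to the walls, and from the first kind to the second.

Let $N=(\F^r)^b$. For every $T$, add $\hat T\otimes N$ to the complex as a direct summand. Its part $\bar T\otimes N$ occupies the same cells as $T$, so together they form one sheet with coefficient space $\F^{qr}\oplus N$. Identify this space with $V_1\oplus\cdots\oplus V_\nu$, where $V_a=\F^r$, in such a way that the projection onto $N$ becomes
\begin{align}
\eta(v_1,\ldots,v_\nu)=\Big(\sum_{a\equiv i\ (\mathrm{mod}\ b)}v_a\Big)_{i=1,\ldots,b}\ .
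\end{align}
Thus $\F^{qr}=\ker\eta$, and $\eta$ is injective on any $b$ consecutive summands. In the order of sheets, $T$ is followed immediately by its walls of the first kind and then those of the second.\\

\tb{Step 3 (split the sheets):}
Replace each original slot $p$ by $\nu$ slots $p_1,\ldots,p_\nu$. If $p$ is occupied, use lemma~\ref{lem:split}(b) with the summands $V_a$. Otherwise insert $\nu-1$ empty slots after $p=p_1$. Call the result $A^\flat$.\\

\tb{Step 4 (split the walls):}
Replace each wall slot by three groups of $b$ slots. The groups receive, respectively, the walls of the first kind, the even walls and the odd walls. Each wall is split into $b$ sheets of rank $r$. The result is $A'$. Every slot of $A$ has become
\begin{align*}
\lambda=q+4b+1
\end{align*}
slots of $A'$.

\begin{lemma}[One step]\label{lem:step}
The following hold, with implied constants independent of $b$, $q$ and $r$.
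\begin{enumerate}
\item[(a)] $A'$ is a layered complex. It reduces to $A^\flat$ with a range of $O(1)$ slots of $A^\flat$. In turn, $A^\flat$ reduces to $A\oplus\mathcal J$ with a range of $O(1)$ slots of $A$, where $\mathcal J$ is concentrated in degree $1$.
\item[(b)] Let $\mu:A^\flat\to\mathcal J$ be the corresponding component of $\pi$. Let $s\in A^\flat$ have degree $1$ and lie in a box of at most $b-6$ slots per side. If $\mu s=0$, then $s=\delta e$ for some $e$ within three slots of that box.
\end{enumerate}
\end{lemma}

The case $D=2$ shows what is happening. The sheet $T$ has become $\nu$ parallel wires, and each wall imposes the parity checks $\eta$ on them. Between two consecutive walls, a wire carries a \emph{charge}, the sum of its syndromes. For a syndrome produced by an error, $\eta$ of the charges must equal the total syndrome on the two walls. This is the relation $\mu s=0$. A small cluster touches fewer than $b$ wires, on which $\eta$ is injective, so it can carry no net charge. The proof is in appendix~\ref{app:step}.

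\subsection{Definition of nested codes}

\tb{The seed:}
Let $X=Z=\F^K$ and $Q=\F^{3K}$. Let $G:X\to Q$ and $H:Q\to Z$ satisfy $HG=0$. Take three slots per axis, and the intervals
\begin{align*}
I^{c}=\{2^-,2^+,3^-\},\qquad I^{o}=\{1^+,2^-,2^+\}.
\end{align*}
Place three sheets in the middle slots:
\begin{center}
\begin{tabular}{c|ccc}
coefficients & $x$ & $y$ & $z$\\\hline
$X$ & normal & $I^c$ & $I^c$\\
$Q$ & $I^o$ & normal & $I^c$\\
$Z$ & $I^o$ & $I^o$ & normal
\end{tabular}
\end{center}
Couple the first to the second by $G$, and the second to the third by $H$, at every cell of the common interval. For $D=2$, omit $X$ and the $x$ axis, and set $G=0$.

This is a layered complex. Each sheet has one-dimensional cohomology per coefficient, so cancellation inside the sheets reduces it to $X\xrightarrow{G}Q\xrightarrow{H}Z$. Its transpose has the same form, with $x$ and $z$ exchanged.\\

\tb{The hierarchy:}
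Put
\begin{align*}
q_j=bj^2,\qquad \lambda_j=q_j+4b+1,\qquad r_j=q_1\cdots q_j,\qquad \ell_j=\lambda_1\cdots\lambda_j,
\end{align*}
with $r_0=\ell_0=1$. The overhead is bounded:
\begin{align}
1\leq \ell_j/r_j\leq\prod_{i\geq1}(1+5/i^2)<\infty.\label{eq:overhead}
\end{align}
Take $K=mr_J$. Split the sheets of the seed into $m$, $3m$ and $m$ sheets of rank $r_J$, and call the result $A_J$.

For $j=J,\ldots,1$, obtain $A_{j-1}$ from $A_j$ by one step with $q=q_j$. If $D=3$ and $j$ is even, transpose the complex before and after the step. The \emph{nested code} is $A_0$. All its sheets have rank one.

The constants $b$ and then $m_0$ will be taken sufficiently large. Given $L$, choose the largest $J$ with $(3m_0+2)\ell_J\leq L$, and then the largest $m$ with $(3m+2)\ell_J\leq L$. The code fits in the lattice. Moreover $m_0\leq m=O(J^2)$, and $K=\Theta(L)$ by Eq.~(\ref{eq:overhead}).

Each generator of $A_j$ corresponds to a cube of $\ell_j^D$ sites, and we place it at the center. Distances are measured in the maximum norm. By lemma~\ref{lem:step}(a), $A_0$ reduces to $A_j$ plus a summand with zero differential in degrees $\pm1$. The ranges of successive steps form a series dominated by its last term, so this reduction has range $O(\ell_j)$, with a constant independent of $b$. In particular $\Ho^0(A_0)\cong\ker H/\operatorname{Im}G$, and
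\begin{align}
k\geq K.\label{eq:k}
\end{align}

\section{Distance and memory time}\label{sec:proof}

We treat bit-flip errors $E\in A_0^0$. Their syndromes $s=\delta E$ are called \emph{valid}, and we identify a syndrome with its support. For $D=3$, phase errors are treated by transposing, which exchanges odd with even $j$, $x$ with $z$, and $H$ with $G^{\mathsf T}$.

\subsection{Clusters and cores}

\begin{lemma}[Isolated clusters]\label{lem:cluster}
There is a constant $c_1\geq1$ such that the following holds for all large $b$, with $R_j=c_1\ell_j$. Let $j\leq J$ be odd, and let $s_1+s_2$ be a valid syndrome. Suppose that $s_1$ has diameter at most $\ell_{j-1}$ and lies at distance more than $R_j$ from $s_2$. Then $s_1=\delta e$ for some $e$ within distance $R_j$ of $s_1$.
\end{lemma}

\begin{proof}
Let $A^\flat$ be the intermediate complex of step $j$. Reduce $A_0$ to $A^\flat\oplus\mathcal J'$, where $\mathcal J'$ has zero differential and nothing in degree $0$.

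Both $\mu\pi$ and the $\mathcal J'$ component of $\pi$ vanish on valid syndromes. They have range $O(\ell_j)$, so for large $c_1$ they vanish on $s_1$ and $s_2$ separately.

The support of $\pi s_1$ spans $O(1)$ slots of $A^\flat$, with a constant independent of $b$. For large $b$, lemma~\ref{lem:step}(b) therefore gives $\pi s_1=\delta e'$ with $e'$ nearby. By Eq.~(\ref{eq:red}), $s_1=\delta(\iota e'+hs_1)$.
\end{proof}

We fix $b$ so that the lemma holds and $b\geq10c_1$.\\

\tb{Cleaning:}
An \emph{$R$-component} of a set is a connected component when points at distance at most $R$ are joined. Given a valid syndrome $s$, perform rounds $j=1,3,5,\ldots$ up to $J$. In round $j$, erase every $R_j$-component of the current syndrome whose diameter is at most $\ell_{j-1}$. To erase it, use an error given by lemma~\ref{lem:cluster}, chosen by a fixed rule from the component and $j$.

Let $\phi(s)$ be the sum of all these errors, and let
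\begin{align*}
W(s)=s+\delta\phi(s)\subseteq s
\end{align*}
be what remains. It is a valid syndrome.

Cleaning is local. First, $\phi(s)$ lies within $O(\ell_J)$ of $s$. Second, suppose that two syndromes agree outside a ball. A small $R_j$-component farther than $R_j$ from the ball is a component of both. Hence round $j$ enlarges the region of disagreement by at most $3R_j$. A single spin flip therefore changes $\phi(s)$ only within distance $O(\ell_J)$.

Call a set of checks a \emph{core} if, for every round $j$, all its $R_j$-components have diameter greater than $\ell_{j-1}$. The set $W(s)$ is a core: later rounds remove only unions of $R_j$-components, so every $R_j$-component of $W(s)$ is one that survived round $j$. The family of cores does not depend on $G$ or $H$.

\begin{lemma}[Counting cores]\label{lem:count}
There is a constant $\Gamma\geq2$, independent of $L$, such that there are at most $\Gamma^w$ cores of size $w$. A nonempty core has size at least $2^{M-1}$, where $M$ is the number of rounds.
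\end{lemma}

The reason is that the points of a core come in pairs at every scale, so only the smallest scales contribute much entropy. The proof is in appendix~\ref{app:count}.

\subsection{The rank of an error}

Fix $G$, and let $\mathcal H$ be the vector space of all $H$ with $HG=0$. Write $A_0=\mathcal B\oplus\mathcal Z$, where $\mathcal Z$ is spanned by all the sheets and walls descended from the seed sheet $Z$. Then
\begin{align}
\delta=\begin{pmatrix}\delta_{\mathcal B}&0\\ \kappa_H&\delta_{\mathcal Z}\end{pmatrix},\label{eq:block}
\end{align}
where $\delta_{\mathcal B}$ and $\delta_{\mathcal Z}$ do not depend on $H$, and $\kappa_H$ is \emph{linear} in $H$.

Indeed, this holds for the seed. The construction only copies blocks, changes bases within sheets, adds summands independent of $H$, transposes, and forms the products $g_af_a$. Each operation preserves the property, because a product of two matrices of the form~(\ref{eq:block}) again has that form.

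Every cancellation has a block-diagonal $h$ that is independent of $H$. So the map $\pi$ from $A_0$ to $X\to Q\to Z$ is block triangular, with diagonal blocks independent of $H$. We denote their relevant parts by $\pi_{\mathcal B}:\mathcal B^0\to Q$ and $\sigma:\mathcal Z^1\to Z$. Note that $\sigma\delta_{\mathcal Z}=0$.

For an error $E$, define a linear map and its rank:
\begin{align}
\Psi_E:\mathcal H\to Z,\qquad \Psi_E(H)=\sigma\kappa_HE_{\mathcal B},\qquad \rho(E)=\operatorname{rank}\Psi_E .
\end{align}
These depend on $G$ and $E$, but not on the actual choice of $H$. They have three properties.
\begin{enumerate}
\item[(R1)] $\rho(E+E')\leq\rho(E)+\rho(E')$.
\item[(R2)] If $\delta_{\mathcal B}E_{\mathcal B}=0$, then $\rho(E)$ is $0$ or $K$. If $\delta E=0$, then $\rho(E)=0$ exactly when $E$ is a stabilizer.
\item[(R3)] If $E$ lies in a slab of thickness $a$ in the $z$ direction, then $\rho(E)\leq(a/\ell_J+O(1))K/m$.
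\end{enumerate}

Property (R1) holds because $\Psi_E$ is linear in $E$.

For (R2), the identity $\pi\delta=\delta\pi$ gives $\Psi_E(H)=He$ with $e=\pi_{\mathcal B}E_{\mathcal B}$. The map $H\mapsto He$ is zero if $e\in\operatorname{Im}G$, and is onto $Z$ otherwise. If $\delta E=0$, then $e$ represents the logical class of $E$.

For (R3), the map $\sigma$ first passes to $A_J$, with range $O(\ell_J)$. There $\mathcal Z$ consists of $m$ parallel sheets normal to $z$, spaced by $\ell_J$. Each is then mapped into its own summand of $Z$, of dimension $K/m$.

We fix $m_0$ so large that an error in any of the slabs of thickness $O(\ell_J)$ occurring below has $\rho\leq K/100$.

\begin{lemma}[Rank gap]\label{lem:rank}
There is a constant $\epsilon>0$ with the following property. Call a core \emph{small} if its size is at most $\epsilon K$. Choose $(G,H)$ uniformly among the pairs with $HG=0$. With probability $1-2^{-\Omega(K)}$, every error $E$ whose syndrome is a sum of two small cores satisfies
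\begin{align*}
\rho(E)<K/4\qquad\mbox{or}\qquad\rho(E)\geq K/2 .
\end{align*}
For $D=3$, the same holds simultaneously for phase errors.
\end{lemma}

\begin{proof}
Condition on $G$, so that $H$ is uniform in $\mathcal H$. Fix two small cores, with sum $s$. Consider the errors $E$ with
\begin{align*}
\delta_{\mathcal B}E_{\mathcal B}=s_{\mathcal B},\qquad \rho(E)<K/2 .
\end{align*}
These conditions do not involve $H$. The sum of two such errors has $\rho<K$ by (R1), and hence $\rho=0$ by (R2). So all of them have the same map $\Psi_E=\Psi$.

If one of them satisfies $\delta E=s$, then $s_{\mathcal Z}=\kappa_HE_{\mathcal B}+\delta_{\mathcal Z}E_{\mathcal Z}$, and therefore
\begin{align*}
\Psi(H)=\sigma s_{\mathcal Z}.
\end{align*}
When $\Psi$ has rank at least $K/4$, this event has probability at most $2^{-K/4}$.

By lemma~\ref{lem:count}, there are at most $4\Gamma^{2\epsilon K}$ pairs of small cores. Choose $\epsilon$ with $\Gamma^{2\epsilon}\leq2^{1/8}$ and take a union bound. For phase errors, condition on $H$ instead.
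\end{proof}

From now on we fix $(G,H)$ for which the conclusion holds.

\subsection{Proof of the main theorem}

Locality was checked in section~\ref{sec:layered}, and Eq.~(\ref{eq:k}) gives $k=\Omega(L)$.\\

\tb{Code distance:}
Let $E$ be a nontrivial logical operator. Let $E_u$ be its part in the layers $z\leq u$, and put $s_u=\delta E_u$. A check in $s_u$ must meet $E$ on both sides of the cut. So $s_u$ lies next to the cut, and
\begin{align}
|s_u|\leq3\,|E_{u+1}+E_u|.\label{eq:slice}
\end{align}

By (R2), $\rho(E_u)$ goes from $0$ to $K$ as $u$ increases. Let $u_0$ be the first value with $\rho(E_{u_0})\geq K/3$. For $u_0\leq u\leq u_0+m\ell_J/20$, properties (R1) and (R3) give
\begin{align*}
\Big|\rho\big(E_u+\phi(s_u)\big)-\frac K3\Big|\leq\frac K{20}+\frac{3K}{100}<\frac K{12}.
\end{align*}
This rank lies in the gap of lemma~\ref{lem:rank}. The syndrome of $E_u+\phi(s_u)$ is the core $W(s_u)$, which therefore is not small. Hence $|s_u|>\epsilon K$. Summing Eq.~(\ref{eq:slice}) over these $u$, and using $m\ell_J\geq K$, we obtain
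\begin{align*}
d\geq\epsilon K^2/60=\Omega(L^2).
\end{align*}

\tb{The decoder:}
For small cores that are valid syndromes, write $W\sim W'$ if there is an error $F$ with $\delta F=W+W'$ and $\rho(F)<K/4$. By (R1) and lemma~\ref{lem:rank}, this is an equivalence relation.

In each class choose a base point $W_*$ and an error $\theta(W_*)$ with syndrome $W_*$. The base point of the class of $\emptyset$ is $\emptyset$, with $\theta(\emptyset)=0$. For $W\sim W_*$ put
\begin{align*}
\theta(W)=\theta(W_*)+F_W,\qquad\mbox{where}\quad\delta F_W=W+W_*,\quad\rho(F_W)<K/4,
\end{align*}
and $F_{W_*}=0$. This follows the pattern of Ref.~\cite[Lemma 3]{YuanSC}. For a valid core that is not small, let $\theta(W)$ be any error with syndrome $W$. The decoder is
\begin{align}
\mathcal D(s)=\phi(s)+\theta(W(s)).
\end{align}

Let $E_t$ be the error at time $t$, starting from $E_0=\mathcal D(s_0)$. Write $s_t=\delta E_t$ and $W_t=W(s_t)$. We claim that decoding succeeds if the core stays small throughout $[0,t]$. Put
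\begin{align*}
F_t=E_t+\phi(s_t)+\theta(W_0),\qquad\mbox{so that}\quad F_0=0,\quad\delta F_t=W_t+W_0 .
\end{align*}
A spin flip changes $F_t$ only in a ball of radius $O(\ell_J)$, and so changes $\rho(F_t)$ by at most $K/100$. The rank cannot jump the gap of lemma~\ref{lem:rank}, so $\rho(F_t)<K/4$ at all times. In particular $W_t\sim W_0$. The error left after decoding is
\begin{align*}
E_t+\mathcal D(s_t)=F_t+F_{W_0}+F_{W_t}.
\end{align*}
It has zero syndrome and rank less than $3K/4$. By (R2) it is a stabilizer, which proves the claim.\\

\tb{Memory time:}
In equilibrium, any given set of $w$ checks is entirely violated with probability at most $e^{-\beta w}$ (fact~\ref{fact:gibbs} in appendix~\ref{sec:review}). Choose $\beta_0$ with $e^{\beta_0/2}\geq2\Gamma$. Since $W(s)\subseteq s$, lemma~\ref{lem:count} gives
\begin{align}
\Pr\nolimits_\beta\big(|W(s)|\geq w_0\big)\leq\sum_{w\geq w_0}(\Gamma e^{-\beta})^w\leq2e^{-\beta w_0/2}.\label{eq:tail}
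\end{align}

Suppose the core is not small at some time in $[0,t]$. Then either it is not small at time $t$, or a jump occurs from a syndrome whose core is not small. The syndrome process is stationary, and its total jump rate is at most $3n$, where $n\leq6L^3$ is the number of spins. Counting both types of error, the failure probability is at most
\begin{align*}
4(1+3nt)\,e^{-\beta\epsilon K/2}\leq(1+t)\,e^{-c\beta L}
\end{align*}
for a suitable $c>0$ and all large $L$. This proves theorem~\ref{thm:main}.

\section{Discussion and open questions}\label{sec:open}

\subsection{Other dimensions}

We use the fact that sheets have codimension one, so that a bundle can be pulled apart along a single axis. This is why the theorem covers classical codes for $D=2$ and quantum codes for $D=3$. We have not removed the polylogarithmic losses of Ref.~\cite{YuanSC} for $D\geq4$. Nor have we constructed classical codes with $k$ and $\log T$ both of order $L^{D-1}$ for $D\geq3$.

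\subsection{Reading and writing}

The cleaning $\phi$ needs only connected components and linear algebra, so it runs in polynomial time. We know no efficient way to compute $\theta$, but it is needed only when the core is nonempty at the moment of writing or reading. By lemma~\ref{lem:count} and Eq.~(\ref{eq:tail}), this has probability $\exp(-L^{\Omega(1/\log\log L)})$. Using $\phi$ alone adds only this amount to the failure probability. The memory time $e^{\Omega(\beta L)}$ is thus also achieved by a polynomial-time decoder.

As in Refs.~\cite{BDL,YuanSC}, the system starts in equilibrium within a logical sector. We do not prove that it gets there quickly from a ground state.

\subsection{Explicit and practical versions}

The only random ingredient is the pair $(G,H)$, and an explicit choice would be of interest. We have not optimized the constants, and the temperature $1/\beta_0$ given by the proof is very low. Whether optimal parameters are compatible with stability under general local perturbations of the Hamiltonian is not addressed here.

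\appendix

\section{Review of codes in a heat bath}\label{sec:review}

\tb{Codes:}
In a complex $C^{-1}\to C^0\to C^1$, a bit-flip error $E\in C^0$ violates the $Z$-checks $\delta E$. Errors in $\delta C^{-1}$ are stabilizers and act trivially. The logical bit-flip operators form $\Ho^0(C)$, and $k=\dim\Ho^0(C)$. Phase errors are described by the transposed complex. The distance $d$ is the least weight of a nontrivial logical operator of either type. For a classical code, the only stabilizer is $0$ and there are no phase errors.\\

\tb{Thermal dynamics:}
The energy is the number of violated checks. The Gibbs distribution gives each valid syndrome $s$ a probability proportional to $e^{-\beta|s|}$, independently for the two types.

Each single-spin flip, or single-qubit Pauli operator, is applied at a rate at most $1$. The rates depend only on the syndrome and obey detailed balance. The Davies master equation with single-qubit Pauli couplings acts in this way on states of definite syndrome~\cite{AHHH,CLBT}.

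A decoder $\mathcal D$ assigns to each valid syndrome an error with that syndrome. To write, draw $s_0$ from the Gibbs distribution and apply $\mathcal D(s_0)$ to the code state. To read at time $t$, measure $s_t$ and apply $\mathcal D(s_t)$. Recovery fails if the net error is not a stabilizer. The memory time $T$ is the first time at which the failure probability exceeds $1/10$.

The following fact is known; see, for example, Ref.~\cite[Lemma 8]{YuanSC}.

\begin{fact}\label{fact:gibbs}
For any set $W$ of checks of one type, $\Pr_\beta(W\subseteq s)\leq e^{-\beta|W|}$.
\end{fact}

\begin{proof}
Restrict the valid syndromes that contain $W$ to the checks outside $W$. If there are any, they form a coset of the subspace obtained in the same way from the valid syndromes disjoint from $W$. The function $v\mapsto e^{-\beta|v|}$ has nonnegative Fourier coefficients. By Poisson summation, its sum over a coset is at most its sum over the subspace. Hence $\Pr_\beta(W\subseteq s)\leq e^{-\beta|W|}\Pr_\beta(W\cap s=\emptyset)$.
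\end{proof}

\tb{The limit on the memory time:}
The bound $\log T=O(L)$ in Eq.~(\ref{eq:limits}) is proved for stabilizer codes in Ref.~\cite[Appendix C]{YuanSC}. It is not used in the proof of theorem~\ref{thm:main}. We recall the path argument, since it also covers the classical case. Assume that all rates are at least some $\gamma>0$.

There is a nontrivial logical operator $P$ that can be applied spin by spin, with all intermediate syndromes of weight at most $\Delta=O(L)$. For a classical code in $D=2$, flip a codeword row by row. For a stabilizer code in $D=3$, see Ref.~\cite{BT}.

Let $f(E)=\pm1$ be the sign acquired under $E+\mathcal D(\delta E)$ by a logical observable that $P$ flips. The success probability is at most $(1+\langle f,e^{t\mathcal L}f\rangle)/2$, where $\mathcal L$ generates the dynamics and the inner product is taken in equilibrium. Functions that change sign under $P$ form an invariant subspace containing $f$. On it, the Cauchy--Schwarz inequality along the path gives $-\mathcal L\geq2\gamma e^{-\beta\Delta}/n$. Hence $T=O(ne^{\beta\Delta}/\gamma)$.

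\section{Proofs of the lemmas}\label{sec:lemmas}

\subsection{Proof of lemma~\ref{lem:split}}\label{app:split}

Let $\Sigma^\pm$ be spanned by the generators whose coordinate on the given axis is $p^\pm$. Let $d_\pm$ be the part of $\delta$ acting within $\Sigma^\pm$.\\

\tb{Insertion:}
To insert slots before $p$, put a copy of $(\Sigma^-,d_-)$ at each new cell, and map each low copy to the neighboring high copies by the identity. The leftmost copy takes over the map from $\Sigma^-$ to the cell $(p-1)^+$. All maps between different cells are chain maps, so $\delta^2=0$. The block from the new low cells to the new high cells is bidiagonal and invertible, and cancelling it restores the original complex. Insertion after $p$ is symmetric, with copies of $(\Sigma^+,d_+)$.\\

\tb{Splitting:}
By (L3), we may identify $\Sigma^-=\Sigma^+=\Sigma$. The block of $\delta$ from $p^-$ to $p^+$ is then the identity. Let $(\Theta,d_\Theta)=\bigoplus_a\Theta_a$ be the sum of the sheets in the plane, decomposed according to the $V_a$. Let $f_a:\Sigma\to\Theta_a$ and $g_a:\Theta_a\to\Sigma$ be the couplings. The equation $\delta^2=0$ gives
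\begin{align}
f_ad_-=d_\Theta f_a,\qquad d_+g_a=g_ad_\Theta,\qquad d_+=d_-+\sum_ag_af_a .\label{eq:rel}
\end{align}

We claim that
\begin{align}
f_ag_{a'}=0\qquad\mbox{for all }a,a'.\label{eq:fg}
\end{align}
A nonzero term would start at a cell $v^-$ of a sheet $T_1$ in the plane. It would pass through a sheet $S$ at slot $v$, and return to the cell $v^+$ of a sheet $T_2$ in the plane, with the third coordinate unchanged. Since $v$ is occupied, (L3) shows that $T_1$ contains this last cell too. By (L2), $T_1=T_2$. The couplings $T_1\to S\to T_1$ then contradict (L1). This is the only use of (L2) in the construction of the new complex.

Put
\begin{align*}
d_a=d_-+\sum_{a'\leq a}g_{a'}f_{a'},
\end{align*}
so that $d_0=d_-$ and $d_\nu=d_+$. In slot $p_a$, place $(\Sigma,d_{a-1})$ at the low cell, $(\Sigma,d_a)$ at the high cell, and $\Theta_a$ at the marker. Use the couplings $f_a$ and $g_a$, and the identity maps from $p_a^-$ and $p_{a+1}^-$ to $p_a^+$. The cells $p_1^-$ and $p_\nu^+$ keep the maps to and from the neighboring slots.

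Equations~(\ref{eq:rel}) and~(\ref{eq:fg}) give $f_ad_{a'}=d_\Theta f_a$ and $d_{a'}g_a=g_ad_\Theta$ for all $a,a'$. Therefore
\begin{align*}
d_a^2=d_{a-1}^2+g_ad_\Theta f_a+g_ad_\Theta f_a=d_{a-1}^2=\cdots=0 .
\end{align*}
Together with $d_a=d_{a-1}+g_af_a$, these identities say that the new differential squares to zero.

The terms $g_af_a$ are couplings of the form~(\ref{eq:coupling}). Indeed, $f_a$ turns a marker on a second axis into a high cell, so $g_a$ must act on a low cell of the third axis. (For $D=2$ these terms vanish.) They go from a sheet earlier than the one being split to a sheet later than it. So (L1) holds when each split sheet is replaced by its pieces, listed consecutively. Conditions (L2)--(L4) are inherited.

Finally, cancel $p_2^-,\ldots,p_\nu^-$ against $p_1^+,\ldots,p_{\nu-1}^+$. The map $h$ sends a vector at $p_a^+$ to the sum of its copies at $p_{a+1}^-,\ldots,p_\nu^-$. The formula of fact~\ref{fact:cancel} restores the identity from $p_1^-$ to $p_\nu^+$, and all the couplings $f_a$ and $g_a$. Its only other terms are $f_ag_{a'}=0$. So we recover the original complex. \hfill$\square$

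\subsection{Proof of lemma~\ref{lem:step}}\label{app:step}

\tb{The result is layered:}
After step 2, condition (L1) holds by construction.

For (L3), the only newly occupied slots are wall slots. The intervals of old sheets, as well as $\tilde I_p$ and $Y$, contain both cells of a wall slot or neither. Among the original slots, $Y$ ends inside none, and $\tilde I_p$ ends inside one only if $I$ does.

For (L4), $Y$ contains the slot $u_w$. Since the original interval of $T$ has at least two cells, $\tilde I_p$ contains $p_w$ or $(p+1)_w$.

Condition (L2) can fail only in wall planes. So the proof of lemma~\ref{lem:split} applies in step 3.

In step 4 we verify Eq.~(\ref{eq:fg}) differently. The only couplings that start at a wall go from the first kind to the second. This holds after step 2. It survives every splitting, because a new coupling $g_af_a$ comes from a chain of two couplings, and no such chain starts at a wall. For the same reason $f_ag_{a'}=0$ in a wall plane.

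After step 4, two walls in one plane are of the same kind and parity, and their parent sheets have the same normal axis. They are disjoint in each of the three possible cases.
\begin{itemize}
\item If the parents lie in different slots, the intervals $Y$ are disjoint.
\item If the parents are different sheets in one plane, the walls stand over the parents, which are disjoint.
\item If they have the same parent, they are of the second kind, and $\tilde I_p\cap\tilde I_{p'}=\emptyset$ for $|p-p'|\geq2$.
\end{itemize}
Hence $A'$ is layered.\\

\tb{Boxes:}
We keep the symbols $I$, $I_p$, $\tilde I_p$, $Y$, $\bar T$, $U$ and $\dot T$ for the versions lengthened by step 3.

Consider intervals on the axes of $A^\flat$ each of whose ends is a high cell $p_a^+$ with $1\leq a\leq\nu$, or an end of the axis. Include with such an interval the markers of the slots whose low cell it contains. An \emph{admissible box} $\omega$ is a product of such sets.

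The generators in $\omega$ span a subcomplex, denoted by a subscript $\omega$. On each axis and for each $p$, the cells $p_s^-,\ldots,p_1^-$ are all inside $\omega$ or all outside. The whole lattice is admissible. The box in part (b) is contained in an admissible box that extends at most three slots beyond it, and meets at most $b$ slots per side.\\

\tb{Cohomology of a cut sheet:}
We show that
\begin{align}
\Ho^1(\dot T_\omega)\to\Ho^1(\dot T)\quad\mbox{is injective}.\label{eq:inj}
\end{align}

In $\dot I_\omega$, cancel each $p_w^-$ against $p_w^0$. What remains is a direct sum of intervals. At a closed end of $I$ there is a two-cell interval, $\{p_s^-,p_s^+\}$ or $\{p_w^+,p_1^-\}$. It lies in $\omega$ entirely or not at all, and has no cohomology. The other intervals are the nonempty intersections $I_p\cap\omega$, which are open.

So $\dot I_\omega$ has cohomology only in degree $1$. There is one generator for each segment that meets $\omega$, represented by any high cell of that segment in $\omega$. This proves Eq.~(\ref{eq:inj}) for $D=2$.

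By admissibility, $\tilde I_p$ meets $\omega$ exactly when $I_p$ does. The map $\psi$ sends a high cell of $I_p$ to the same cell of $\tilde I_p$. Hence $\psi:\dot I_\omega\to\tilde I_\omega$ is an isomorphism on cohomology.

Apply $1\otimes\psi$ to the first summand of Eq.~(\ref{eq:dotT}) and the identity to the second. This is a chain map $\dot T_\omega\to\dot I'_\omega\otimes\tilde I_\omega$, and it is an isomorphism on cohomology by the five lemma. By the K\"unneth formula, $\dot T_\omega$ has cohomology only in its top degree, which is $1$. A basis is given by the pairs of segments, one of $I'$ and one of $I$, that both meet $\omega$. This proves Eq.~(\ref{eq:inj}) for $D=3$.\\

\tb{Part (a):}
Each of steps 4, 3 and 1 is undone by one cancellation per axis, performed in all slots at once. By lemma~\ref{lem:split} and fact~\ref{fact:cancel}, each has a range of $O(1)$ slots of the coarser complex.

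After undoing step 3, we must also reduce the direct summands $\hat T\otimes N$. First cancel $Y$ down to a single high cell, which leaves $\dot T$. Next, in the factors $\dot I$ and $\tilde I$, cancel everything except one high cell of each segment, the same cell in both. For $D=3$ this leaves one copy of $\dot I'$ per segment of $I$, which we treat in the same way.

Each of these cancellations acts within a segment and the adjacent wall slots. What remains lies in degree $1$; call it $\mathcal J_T$, including the factor $N$. With $\mathcal J=\bigoplus_T\mathcal J_T$, part (a) follows.\\

\tb{Part (b) for a single sheet:}
Suppose first that $A$ has no couplings. Then $A^\flat$ is a direct sum of complexes
\begin{align*}
A^\flat_T=\Big(\bigoplus_{a=1}^\nu\bar T\otimes V_a\Big)\oplus(U\otimes Y\otimes N),
\end{align*}
where the $a$-th sheet is coupled to the walls at the cell $u_a^+$ through $\eta|_{V_a}$. Let $\chi:A^\flat_T\to\dot T\otimes N$ be the chain map that applies $\eta$ on the first summand and sums over the high cells of $Y$ on the second.

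Let $\omega$ be an admissible box meeting at most $b$ slots per side. Let $s\in(A_T^\flat)_\omega$ have degree $1$ and satisfy $\mu s=0$. By Eq.~(\ref{eq:red}), $s$ differs by a coboundary from $\iota\pi s$. Since $\pi s\in T$ and $\iota$ is an inclusion in degree $1$, the element $\iota\pi s$ lies in $\bar T\otimes\ker\eta$, where $\chi$ vanishes. So $\chi s$ is a coboundary in $\dot T\otimes N$. By Eq.~(\ref{eq:inj}), it is a coboundary in $\dot T_\omega\otimes N$.

It remains to show that $\chi$ is injective on $\Ho^1((A^\flat_T)_\omega)$. If $\omega$ misses $Y$, this complex is zero. Otherwise $Y\cap\omega$ is open. Let $V_\omega$ be the sum of the $V_a$ whose markers lie in $\omega$. These are at most $b$ consecutive summands, so $\eta$ is injective on $V_\omega$. Hence $\chi$ induces an isomorphism on cohomology onto the subcomplex
\begin{align*}
\big(\bar T_\omega\otimes\eta(V_\omega)\big)\oplus(U_\omega\otimes N)\ \subseteq\ \dot T_\omega\otimes N .
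\end{align*}
The quotient by this subcomplex is $\bar T_\omega\otimes(N/\eta(V_\omega))$.

By (L4), each interval of $\bar T$ now contains at least $\nu>b$ slots. It is therefore not contained in $\omega$, and its intersection with $\omega$ is not closed. So $\bar T_\omega$ has cohomology only in its top degree, and $\Ho^0(\bar T_\omega)=0$. The long exact sequence gives the required injectivity. Thus $s=\delta e$ with $e\in(A^\flat_T)_\omega$.\\

\tb{Part (b) in general:}
Group the generators of $A^\flat$ according to their parent sheet $T$. By (L1), the differential is block triangular for this grouping. So is $\mu$, since it is built by sums and products from differentials and block-diagonal homotopies. Their diagonal blocks $\delta_T$ and $\mu_T$ do not involve the couplings of $A$, and are those of the previous paragraphs.

Let $s\in A^\flat_\omega$ satisfy $\mu s=0$, and let $T$ be the first parent with $s_T\neq0$. Triangularity gives $\mu_Ts_T=0$. Hence $s_T=\delta_Te_T$ with $e_T\in(A^\flat_T)_\omega$.

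The element $s+\delta e_T$ still lies in $\omega$ and is still killed by $\mu$, since $\mu\delta=0$. It vanishes on $T$ and on all earlier parents. Repeating the argument, we reach zero without ever leaving $\omega$. \hfill$\square$

\subsection{Proof of lemma~\ref{lem:count}}\label{app:count}

Let the rounds be $j_1<\cdots<j_M$, with $j_{i+1}=j_i+2$. Let $W$ be a core of size $w\geq1$. Let $a_i$ be the largest size of a subset of $W$ whose points are pairwise at distance at least $5R_{j_i}$.

We claim that $a_{i-1}\geq2a_i$ for $i\geq2$. Write $j=j_i$. The $R_j$-component of any point of $W$ has diameter greater than $\ell_{j-1}$. Walking along it, we find a partner of that point at distance between $\ell_{j-1}/2$ and $2R_j$.

Add these partners to a $5R_j$-separated set. Points from different pairs are at distance at least $R_j\geq5R_{j-2}$. Points of one pair are at distance at least $\ell_{j-1}/2\geq5R_{j-2}$, because $\lambda_{j-1}\geq b\geq10c_1$. This proves the claim. Hence
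\begin{align*}
1\leq a_i\leq2^{1-i}w ,
\end{align*}
and in particular $w\geq2^{M-1}$.

A maximal separated set is a net. So $W$ meets at most $B_i=\lfloor c_22^{-i}w\rfloor$ of the cubes of side $\ell_{j_i}$, for a constant $c_2$. We specify these cubes from $i=M$ down to $i=1$.

For $i<M$, a cube of side $\ell_{j_{i+1}}$ contains $\Lambda_i=(\lambda_{j_i+1}\lambda_{j_i+2})^D$ cubes of side $\ell_{j_i}$. Let $\Lambda_M$ be the total number of cubes of side $\ell_{j_M}$. Since $m=O(J^2)$, we have $\log\Lambda_i=O(\log(i+1))$ for all $i\leq M$.

At stage $i$ we choose at most $B_i$ cubes out of at most $B_i\Lambda_i$. This can be done in at most $(e\Lambda_i)^{B_i}$ ways. The product over all stages is at most
\begin{align*}
\exp\Big(c_2w\sum_{i\geq1}2^{-i}\log(e\Lambda_i)\Big)=e^{O(w)}.
\end{align*}
Finally, $W$ is a subset of the $O(w)$ checks in the chosen cubes of side $\ell_{j_1}=O(1)$, which gives another factor $2^{O(w)}$. \hfill$\square$

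\end{document}
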